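\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hd}{\mathcal{H}^{d-1}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{assumption}[definition]{Assumption}
\numberwithin{equation}{section}

\begin{document}
\title{Global Weak Solutions and Weak-Strong Uniqueness for Viscous Free
Surface Flows as Limits of a Diffuse Interface Model}
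\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove global existence of weak solutions and weak-strong uniqueness for the
free surface Navier-Stokes equations with surface tension, in two and three
dimensions and for arbitrary data of finite energy. Like varifold solutions of
two-phase flows, the solutions carry a defect. It can be made smaller than any
prescribed positive continuous function of time, and it vanishes as long as a
smooth solution exists. The solutions are constructed from the diffuse interface
model of Abels, Garcke and Gr\"un by letting the interface width, the mobility,
and the density and viscosity of the gas tend to zero. In particular, that model
converges to the classical free surface flow in the limit of infinite density
and viscosity ratio.
\end{abstract}

\noindent{\bf AMS-Classification:} Primary: 35R35; Secondary: 35Q30, 35Q35,
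49Q20, 76D03, 76D45, 76T10

\section{Introduction}

The classical model for a liquid moving through a light gas discards the gas. It
treats the liquid as a viscous fluid bounded by a free surface with surface
tension. Smooth solutions exist for short times, and for all times near
equilibrium, see Solonnikov \cite{Sol91} and Beale \cite{Bea84}. For general
data they do not last, because the surface can run into itself. We refer to
Castro et al.\ \cite{CCFGG} and Coutand and Shkoller \cite{CS} for the case
without surface tension, and to Giga and Gu \cite{GG} for a collapsing bubble
with surface tension. One would therefore like a theory in the manner of Leray:
weak solutions that exist for all times and all data of finite energy, and that
agree with the smooth solution while there is one.

For two fluids with positive viscosities such a theory is available. Varifold
solutions were constructed by Plotnikov \cite{Plo} and Abels \cite{Abe07}, and
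Fischer and Hensel \cite{FH} proved weak-strong uniqueness. On the diffuse
interface side, Abels, Garcke and Gr\"un \cite{AGG} derived a model for fluids
with different densities, and Abels, Depner and Garcke \cite{ADG} showed that it
has global weak solutions. Sharp interface limits were obtained by Abels and
Lengeler \cite{AL} and, for Allen-Cahn variants, in \cite{AFM,AFLM,LT}. In all
these works the viscosity is bounded below throughout the domain, so that the
velocity lies in $H^1$. Without the gas, the energy controls the symmetric
gradient only in the liquid. The liquid is merely a set of finite perimeter, on
which Korn's inequality and the trace inequality fail. To our knowledge, no
notion of solution of the free surface problem was known that has both global
existence and weak-strong uniqueness, and the model of \cite{AGG} had not been
justified at infinite contrast. The goal of this paper is to prove these three
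results.

We consider a liquid of density one occupying $F(t)\subset\R^d$, $d=2,3$, and
the system
\begin{equation}\label{FS}
\begin{aligned}
\partial_tv+v\cdot\nabla v-\Div(2\eta Dv)+\nabla p=0,\qquad \Div v&=0
 &&\text{in }F(t),\\
(2\eta Dv-pI)n=-\sigma Hn,\qquad V_n&=v\cdot n&&\text{on }\partial F(t).
\end{aligned}
\end{equation}
Here $Dv=\frac12(\nabla v+\nabla v^T)$, $n$ is the outer normal, $H$ is its
surface divergence, $V_n$ is the normal velocity of the surface, and
$\eta,\sigma>0$. We approximate \eqref{FS} by the model of \cite{AGG},
\begin{equation}\label{AGG}
\begin{aligned}
\partial_t(\rho v)+\Div\big(v\otimes(\rho v+J)\big)-\Div(2\hat\eta Dv)+\nabla p
 &=-\eps\Div(\nabla\p\otimes\nabla\p),\\
\Div v=0,\qquad \partial_t\p+v\cdot\nabla\p&=m\Delta\mu,\\
\mu&=\eps^{-1}W'(\p)-\eps\Delta\p,
\end{aligned}
\end{equation}
with $v=0$ and $\partial_n\p=\partial_n\mu=0$ on the boundary, where
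\[
\rho=\tfrac{1+\p}2+\rho^g\,\tfrac{1-\p}2,\qquad
\hat\eta=\eta\,\tfrac{1+\p}2+\eta^g\,\tfrac{1-\p}2,\qquad
J=-\tfrac{1-\rho^g}2\,m\nabla\mu .
\]
The constants $\rho^g,\eta^g$ are the density and the viscosity of the gas. We
show that weak solutions of \eqref{AGG} converge, for all times, to weak
solutions of \eqref{FS} in the regime
\begin{equation}\label{regime}
\eps^3\ll m\ll\rho^g\to0,\qquad \eta^g\to0 .
\end{equation}
The exponent $3$ is the expected one: for mobilities that vanish faster than
$\eps^3$, the Young-Laplace law can fail in the limit \cite{AL}.

Our weak solutions are not weak solutions in the strictest sense. They may lose
energy to surfaces hidden inside the liquid or the vacuum, and to oscillation or
concentration of the velocity. These effects are bounded by a single scalar
defect $\D(t)\ge0$. We can make $\D$ arbitrarily small, but we do not prove that
it can be made zero after the smooth solution has broken down.

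The proofs rest on three observations. First, viscous dissipation and surface
energy together form an energy of Griffith type, so the velocity belongs to Dal
Maso's space $GSBD$ \cite{DM}. This space was used for voids in elastic solids
by Crismale and Friedrich \cite{CF}. Second, and this is the main point, a stress
field that is traction free on a smooth surface can be integrated by parts on
any rough and cracked domain, with an error controlled by the relative energy
(Lemma~\ref{lem:ibp}). We write the stress as a sum of uniaxial stresses
transversal to the surface and integrate along lines. Slicing as a substitute
for Korn's inequality is familiar in fracture mechanics, see e.g.\ \cite{CCF}.
Third, the capillary stress can be identified by a compactness argument on balls
of radius comparable to $\eps$, which needs only
$\eps^3\|\nabla\mu\|^2\to0$ (Lemma~\ref{lem:stress}).

Several ingredients are borrowed. The form of the relative energy is that of
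\cite{FH}. Bounding a stress defect by an energy defect is standard for
dissipative measure-valued solutions \cite{BDS,FGSW}. Restarting a solution with
lower energy is an idea from work on the Euler system, cf.\ \cite{BFH}. The bound
for the mean value of $\mu$ follows Chen \cite{Chen}.

The article is organized as follows. Section~\ref{sec:prelim} collects notation
and known results. In Section~\ref{sec:exist} we define weak solutions and state
the theorems. Section~\ref{sec:approx} contains the estimates for \eqref{AGG} at
a fixed time, and Section~\ref{sec:proof} the proofs of the theorems. In the
appendix we apply the method to sharp interface two-phase flows and estimate the
error made by neglecting the gas.

\section{Preliminaries}\label{sec:prelim}

We write $\|\cdot\|$ for the $L^2$-norm and $|A|_\op$ for the operator norm of a
symmetric matrix. For a measure $\sR$ with values in the symmetric matrices,
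$\|\sR\|_{\mathcal M}$ is the supremum of $\int A:d\sR$ over all $A\in C_c$ with
$|A|_\op\le1$. Smooth solenoidal fields with compact support in $\Omega$ form
the space $C^\infty_{0,\sigma}(\Omega)$.

\medskip\noindent{\bf Sets of finite perimeter:}
For $F\subset\Omega$ we denote by $\partial^*F$ the reduced boundary in
$\Omega$, by $n$ the outer normal, and we set $P(F)=\Hd(\partial^*F)$. Let
$|\omega|=1$. On almost every line in direction $\omega$, the function $1_F$
jumps exactly at the points of $\partial^*F$, and it jumps down where
$n\cdot\omega>0$. The area formula states that for Borel functions $h\ge0$ the
integral $\int_{\partial^*F}h\,|n\cdot\omega|\,d\Hd$ equals the integral, over
all these lines, of the sum of $h$ over the jump points. See \cite{AFP}.

\medskip\noindent{\bf Generalized functions of bounded deformation:}
We use the vector space $GSBD$ of \cite{DM}, always locally in $\Omega$. Every
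$u\in GSBD$ has an approximate symmetric gradient $e(u)$ and a rectifiable jump
set $J_u$ with one-sided traces. We need two results.

\emph{Slicing} \cite[Theorems 8.1 and 9.1]{DM}. For every unit vector $\omega$
and almost every line in direction $\omega$, the restriction of $u\cdot\omega$
to the line is in $SBV_\loc$. Its approximate derivative is
$e(u)\omega\cdot\omega$, it jumps only at points of $J_u$, and its one-sided
limits there are the $\omega$-components of the traces.

\emph{Compactness} \cite[Theorem 11.3]{DM}. If
$\|u_k\|+\|e(u_k)\|+\Hd(J_{u_k})$ is bounded on a bounded open set, then a
subsequence converges a.e.\ to some $u\in GSBD$, with
$e(u_k)\rightharpoonup e(u)$ in $L^2$ and $\Hd(J_u)\le\liminf\Hd(J_{u_k})$.

\medskip\noindent{\bf Admissible velocities:}
For a set $F$ of finite perimeter, $\St(F)$ consists of all
$u\in L^2(\Omega)^d\cap GSBD$ such that
\[
u=0\text{ outside }F,\quad e(u)\in L^2,\quad \tr e(u)=0,\quad
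c_F(u):=\Hd(J_u\setminus\partial^*F)<\infty .
\]
If $v\in H^1$ and $\Div v=0$, then $u=1_Fv$ belongs to $\St(F)$, with
$e(u)=1_FDv$ and $c_F(u)=0$.

\begin{lemma}\label{lem:closure}
Let $u_k\in\St(F_k)$, with $\|u_k\|+\|e(u_k)\|+P(F_k)+c_{F_k}(u_k)$ bounded.
Then along a subsequence $1_{F_k}\to1_F$ and $u_k\to u$ in $L^1_\loc$,
$e(u_k)\rightharpoonup e(u)$ in $L^2$, $u\in\St(F)$, and
\[
P(F)+c_F(u)\le\liminf\big(P(F_k)+c_{F_k}(u_k)\big).
\]
\end{lemma}
\begin{proof}
Only the inequality requires an argument. The subsets of $\partial^*F$ on which
the inner trace of $u$ equals $-b$ are disjoint for different $b\in\R^d$. Choose
$b$ such that this subset is $\Hd$-null. Then
$J_{u+b1_F}=J_u\cup\partial^*F$ up to a null set. Now apply the compactness
theorem to $u_k+b1_{F_k}$ on bounded open subsets of $\Omega$.
\end{proof}

The lemma also shows that $e(u)$ and $c_F(u)$ are Borel functions of
$(1_F,u)\in L^1_\loc\times L^1_\loc$, so the averages used below make sense.

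\medskip\noindent{\bf An algebraic inequality:}
For symmetric $A$ with $|A|_\op\le1$ and for $|\xi|\le1$ let
$Y(A,\xi)=2A\xi-(A\xi\cdot\xi)\xi-3\xi$. Then for every unit vector $n$
\begin{equation}\label{alg}
An\cdot n-3\le Y(A,\xi)\cdot n,\qquad\text{with equality if }\xi=n .
\end{equation}
Indeed, the left side minus the right side equals
$A(n-\xi)\cdot(n-\xi)-(A\xi\cdot\xi+3)(1-n\cdot\xi)$, and
$|n-\xi|^2\le2(1-n\cdot\xi)$.

\section{Existence and uniqueness of weak solutions}\label{sec:exist}

\subsection{Assumptions and definition of weak solutions}

\begin{assumption}\label{ass:data}
$\Omega$ is either $\R^d$ or a bounded domain with smooth boundary, $d=2,3$. The
set $F_0\subset\Omega$ has finite volume and finite perimeter, and
$v_0\in L^2(\Omega)^d$ vanishes outside $F_0$. We set $\chi_0=1_{F_0}$ and
$E_0=\frac12\|v_0\|^2+\sigma P(F_0)$.
\end{assumption}

\begin{definition}\label{def:weak}
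A weak solution of \eqref{FS} consists of
\begin{itemize}
\item sets $F(t)$ of finite perimeter and volume $|F_0|$, such that
$\chi=1_F\in C([0,\infty);L^1_\loc)$ and $\chi(0)=\chi_0$,
\item a measurable family of probability measures $\nu_t$ on
$L^1_\loc(\Omega)^d$, concentrated on $\St(F(t))$, whose averages we denote by
$\av{\cdot}$, and whose barycenter $v=\av u\in L^\infty(0,\infty;L^2)$ is called
the velocity,
\item a weak-$*$ measurable family $\sR(t)$ of symmetric matrix-valued measures,
and a function $E\colon[0,\infty)\to[0,\infty)$ with $E(0)=E_0$,
\end{itemize}
with the following properties. For all $\zeta\in C_c^\infty(\R^d\times[0,\infty))$
\begin{equation}\label{transport}
\int_0^\infty\!\!\int_\Omega(\chi\,\partial_t\zeta+v\cdot\nabla\zeta)\,dx\,dt
+\int_\Omega\chi_0\zeta(0)\,dx=0 .
\end{equation}
For all $\psi\in C_c^\infty(\Omega\times[0,\infty))^d$ with $\Div\psi=0$
\begin{multline}\label{momentum}
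\int_0^\infty\!\!\int_\Omega\Big(v\cdot\partial_t\psi
+\big(v\otimes v-2\eta\av{e(u)}\big):D\psi\Big)dx\,dt
+\int_\Omega v_0\cdot\psi(0)\,dx\\
+\int_0^\infty\Big(\sigma\int_{\partial^*F}n\otimes n:D\psi\,d\Hd
+\int_\Omega D\psi:d\sR\Big)dt=0 .
\end{multline}
For all $0\le s\le t$
\begin{equation}\label{energy}
E(t)+2\eta\int_s^t\av{\|e(u)\|^2}\,d\tau\le E(s).
\end{equation}
Finally, the defect $\D=E-\frac12\|v\|^2-\sigma P(F)$ satisfies for almost all $t$
\begin{equation}\label{defect}
\|\sR\|_{\mathcal M}\le3\D,\qquad
\big\langle\tfrac12\|u-v\|^2+\sigma c_F(u)\big\rangle\le\D .
\end{equation}
\end{definition}

\begin{remark}\upshape
(i) If $\D(t)=0$, then $\sR(t)=0$, $\nu_t$ is the Dirac mass at $v(t)$, and
$v(t)$ has no jumps inside the liquid. For $\D\equiv0$, equations
\eqref{transport} and \eqref{momentum} are what one obtains from \eqref{FS} by
integration by parts.

(ii) The test functions are solenoidal everywhere. Hence a bubble enclosed by
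the liquid is treated as an incompressible gas without mass or viscosity. In a
bounded $\Omega$ the definition imposes only impermeability at the wall.
\end{remark}

\subsection{Main theorems}

\begin{theorem}[Existence]\label{thm:exist}
Let Assumption~\ref{ass:data} hold and let $\delta\colon[0,\infty)\to(0,\infty)$
be continuous. Then there is a weak solution of \eqref{FS} with
$\D(t)\le\delta(t)$ for almost all $t$.
\end{theorem}

By a \emph{smooth solution} on $[0,T]$ we mean a smooth family of smooth bounded
open sets $F^*(t)\Subset\Omega$, with $\Omega\setminus\overline{F^*(t)}$
connected, together with a velocity $V$ and a pressure $p$ that are smooth up to
the boundary and solve \eqref{FS}. We write $\chi^*=1_{F^*}$ and
$\Gamma=\partial F^*$.

We extend $V$ and $p$ smoothly with compact support in $\Omega$, and we can
arrange that $\Div V=0$ everywhere. Indeed, the divergence of any such extension
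vanishes to infinite order on $\Gamma$ and has mean zero on the connected set
$\Omega'\setminus\overline{F^*(t)}$, for a large smooth $\Omega'\Subset\Omega$.
It is removed by Bogovski\u{\i}'s operator \cite[Section III.3]{Gal}. To get
smoothness in $t$, one applies this operator on the domain at time $0$, after a
Piola transform with the flow of the extension.

Let $\sd$ be the signed distance to $\Gamma$, positive outside $F^*$, and let it
be smooth on $\{|\sd|<2r_0\}\Subset\Omega$. We set
\[
\xi=\gamma(\sd)\nabla\sd,\qquad \vartheta=\beta(\sd).
\]
Here $\gamma$ is smooth, even and supported in $(-r_0,r_0)$, with $\gamma(0)=1$
and $0\le\gamma(s)\le1-c\min(s^2,1)$. The function $\beta$ is smooth, odd and
nondecreasing, equal to $s$ near $0$ and constant for $s\ge r_0$. The relative
energy of a weak solution is
\begin{equation}\label{relE}
\E=\D+\tfrac12\|v-\chi V\|^2+\sigma\int_{\partial^*F}(1-n\cdot\xi)\,d\Hd
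+\int_\Omega|\chi-\chi^*|\,|\vartheta|\,dx .
\end{equation}
At $t=0$ it is evaluated with $F_0$, $v_0$ and $\D(0)=0$.

\begin{theorem}[Weak-strong uniqueness]\label{thm:unique}
Given a smooth solution on $[0,T]$, there is a constant $C$ such that every weak
solution satisfies, for almost all $t\in(0,T)$,
\[
\E(t)+\eta\int_0^t\av{\|e(u)-\chi DV\|^2}\,d\tau\le C\,\E(0).
\]
In particular, if $F_0=F^*(0)$ and $v_0=\chi_0V(0)$, then $F=F^*$, $v=\chi^*V$
and $\D=0$ almost everywhere on $(0,T)$.
\end{theorem}

For the diffuse interface model we set $\Omega_k=\Omega$ if $\Omega$ is bounded,
and $\Omega_k=B_k(0)$ otherwise.

\begin{assumption}\label{ass:approx}
\begin{enumerate}
\item[(i)] $0<\rho^g_k\le1$, $0<\eta_k^g\le\eta$, and the quantities $\rho^g_k$,
$\eta_k^g$, $m_k/\rho_k^g$ and $\eps_k^3/m_k$ tend to zero.
\item[(ii)] $W_k\in C([-1,1])\cap C^2(-1,1)$ is nonnegative, $W_k''$ is bounded
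below, and $W_k'(s)\to\pm\infty$, $W_k''(s)/|W_k'(s)|\to\infty$ as $s\to\pm1$.
\item[(iii)] $W_k\to W$ uniformly, where $W(\pm1)=0$, $W>0$ on $(-1,1)$, and
$\int_{-1}^1\sqrt{2W}=\sigma$.
\end{enumerate}
\end{assumption}

The main example is the logarithmic potential
\begin{equation}\label{logpot}
W_k(s)=\tfrac{\theta_k}2\big((1+s)\ln(1+s)+(1-s)\ln(1-s)\big)
-\tfrac{\theta_c}2s^2+c_k,\qquad\theta_k\to0,
\end{equation}
with $c_k$ chosen such that $\min W_k=0$. Its wells $\pm b_k$ tend to $\pm1$,
and $\sigma=\frac\pi2\sqrt{\theta_c}$.

Let $(v_k,\p_k,\mu_k)$ be weak solutions of \eqref{AGG} on $\Omega_k$ in the
sense of \cite{ADG}, recalled in Section~\ref{sec:ADG}. We write $\rho_k$,
$\eta_k$, $J_k$ for $\rho$, $\hat\eta$, $J$, and
\[
f_k=\tfrac{\eps_k}2|\nabla\p_k|^2+\eps_k^{-1}W_k(\p_k),\qquad
E_k=\int_{\Omega_k}\big(\tfrac12\rho_k|v_k|^2+f_k\big)\,dx .
\]
We call the initial data \emph{prepared} if $\p_k(0)\to2\chi_0-1$ in $L^1_\loc$,
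$\limsup E_k(0)\le E_0$, and
$\int\rho_kv_k(0)\cdot\psi\to\int v_0\cdot\psi$ for all
$\psi\in C^\infty_{0,\sigma}(\Omega)$.

\begin{theorem}[Sharp interface limit]\label{thm:limit}
Let Assumptions~\ref{ass:data} and~\ref{ass:approx} hold, and let the initial
data be prepared. Then there is a weak solution of \eqref{FS} such that, along a
subsequence and for every $T<\infty$,
\[
\p_k\to2\chi-1\ \text{ in }C([0,T];L^1_\loc),\qquad
\rho_kv_k\overset{*}{\rightharpoonup}v\ \text{ in }L^\infty(0,\infty;L^2).
\]
If $(F_0,v_0)$ are the initial data of a smooth solution on $[0,T]$, then the
whole sequence satisfies $\p_k\to2\chi^*-1$ in $C([0,T];L^1_\loc)$ and
$\int_0^T\!\int\rho_k|v_k-V|^2\to0$.
\end{theorem}

\section{The diffuse interface approximation}\label{sec:approx}

\subsection{Solutions of the approximate problem}\label{sec:ADG}

We use the main theorem of \cite{ADG}. Let Assumption~\ref{ass:approx}(ii) hold,
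let $v_k(0)\in L^2_\sigma(\Omega_k)$, and let
$\p_k(0)\in H^1(\Omega_k;[-1,1])$ have its mean value in $(-1,1)$. Then
\eqref{AGG} has a global weak solution with
\begin{gather*}
v_k\in BC_w([0,\infty);L^2_\sigma)\cap L^2(0,\infty;H^1_0),\qquad
\p_k\in BC_w([0,\infty);H^1),\qquad|\p_k|\le1,\\
\p_k\in L^2_\loc([0,\infty);H^2),\qquad
W_k'(\p_k)\in L^2_\loc([0,\infty);L^2),\qquad
\mu_k\in L^2_\loc([0,\infty);H^1).
\end{gather*}
The momentum equation holds when tested with solenoidal fields of compact
support. The equation for $\p_k$ holds when tested with functions that are
smooth up to the boundary, and the equation for $\mu_k$ holds almost everywhere.
For almost all $s\ge0$, including $s=0$, and all $t\ge s$,
\begin{equation}\label{energyk}
E_k(t)+\int_s^t\Big(Q_k+m_k\|\nabla\mu_k\|^2\Big)d\tau\le E_k(s),\qquad
Q_k:=\int_{\Omega_k}2\eta_k|Dv_k|^2\,dx .
\end{equation}
At almost every time the chain rule gives
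\begin{equation}\label{noether}
\Div\big(f_kI-\eps_k\nabla\p_k\otimes\nabla\p_k\big)=\mu_k\nabla\p_k .
\end{equation}
Outside $\Omega_k$ we extend $v_k$ and $f_k$ by zero and $\p_k$ by $-1$. In the
rest of this section the functions do not depend on time.

\subsection{Compactness at a fixed time}

Let $G_k(s)=\int_{-1}^s\sqrt{2W_k}$.

\begin{lemma}\label{lem:static}
Let $\p_k\in H^1(\Omega_k;[-1,1])$, with $\int f_k$ bounded.
\begin{enumerate}
\item[(a)] Along a subsequence, $\p_k\to2\chi-1$ and $G_k(\p_k)\to\sigma\chi$ in
$L^1_\loc$, where $\chi=1_F$ and $\sigma P(F)\le\liminf\int f_k$.
\item[(b)] Let in addition $v_k\in H^1(\Omega_k)^d$ be solenoidal, with
$\int(\rho_k|v_k|^2+\eta_k|Dv_k|^2)$ bounded. Then a further subsequence of
$\rho_kv_k$ converges in $L^1_\loc$. Whenever $\p_k\to2\chi-1$ and
$\rho_kv_k\to u$, we have $u\in\St(F)$,
$\eta_kDv_k\rightharpoonup\eta\,e(u)$ in $L^2$, and
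\begin{gather*}
\|u\|^2\le\liminf\int\rho_k|v_k|^2,\qquad
\eta\|e(u)\|^2\le\liminf\int\eta_k|Dv_k|^2,\\
\sigma\big(P(F)+c_F(u)\big)\le\liminf\int f_k .
\end{gather*}
\end{enumerate}
\end{lemma}
\begin{proof}
(a) This is the argument of \cite{Mod}, and it uses only $\eps_k\to0$ and
Assumption~\ref{ass:approx}(iii). We have $|\nabla G_k(\p_k)|\le f_k$, the
functions $G_k$ converge uniformly to a strictly increasing function, and
$\int W_k(\p_k)\to0$.

(b) Let $F_k^s=\{\p_k>s\}$ for $s\in(-1,1)$. The coarea formula and Fatou's lemma
give
\begin{equation}\label{coarea}
\int_{-1}^1\sqrt{2W(s)}\,\liminf_kP(F_k^s)\,ds\le\liminf_k\int f_k ,
\end{equation}
with perimeters taken in $\Omega_k$. Set $u_k^s=1_{F_k^s}v_k$. On $F_k^s$ we have
$\rho_k\ge\frac{1+s}2$ and $\eta_k\ge\eta\frac{1+s}2$, so $u_k^s$ and
$1_{F_k^s}Dv_k$ are bounded in $L^2$. Moreover $1_{F_k^s}\to\chi$,
$\rho_k\to\chi$ and $\eta_k\to\eta\chi$ locally in measure. By the Cauchy-Schwarz
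inequality it follows that
\[
\rho_kv_k-u_k^s\to0,\qquad \eta_kDv_k-\eta1_{F_k^s}Dv_k\to0
\qquad\text{in }L^1_\loc .
\]
If $\liminf P(F_k^s)<\infty$, we apply Lemma~\ref{lem:closure} to $u_k^s$ along a
subsequence that realizes this lower limit. Every subsequence admits such an
$s$, by \eqref{coarea}. This proves the compactness, the inclusion
$u\in\St(F)$ and the convergence of $\eta_kDv_k$. It also gives
$P(F)+c_F(u)\le\liminf P(F_k^s)$ for every $s$, which we insert in
\eqref{coarea}. The other two inequalities follow from weak lower
semicontinuity, since $\rho_k^2\le\rho_k$ and $\eta_k^2\le\eta\eta_k$.
\end{proof}

\subsection{The capillary stress}

Fix $0\le g\in C_c^\infty(B_1)$ such that $\sum_{j\in\frac12\mathbb Z^d}g(\cdot-j)=1$.
We write $\chi_\p=1_{\{\p>0\}}$.

Let $\p\in H^1(B_1;[-1,1])$, $\eps\le1$,
$f=\frac\eps2|\nabla\p|^2+\eps^{-1}W_k(\p)$ and $\Lambda=\int_{B_1}f$. For large
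$k$ we claim that
\begin{equation}\label{iso}
\min\Big(\int_{B_1}\chi_\p,\int_{B_1}(1-\chi_\p)\Big)
\le C\min\big(1,\Lambda^{\frac d{d-1}}+\eps\Lambda\big)\le C\Lambda .
\end{equation}
Indeed, $W_k\ge c>0$ on $[-\frac12,\frac12]$. Hence
$|\{|\p|\le\frac12\}|\le C\eps\Lambda$, and some set $\{\p>s\}$ with
$0<s<\frac12$ has perimeter at most $C\Lambda$ in $B_1$. The relative
isoperimetric inequality gives \eqref{iso}.

\begin{lemma}\label{lem:local}
For every $\delta>0$ there are $L\ge1$ and $k_0$ with the following property.
Let $k\ge k_0$, $\eps=1/L$ and $\p\in H^2(B_1;[-1,1])$. Suppose that
$\mu=\eps^{-1}W_k'(\p)-\eps\Delta\p$ lies in $H^1(B_1)$ and that
$\|\nabla\mu\|\le1$. Then for all constant $A$ and $\xi$ with $|A|_\op\le1$,
$|\xi|\le1$,
\begin{equation}\label{local}
\int g\,(\eps A\nabla\p\cdot\nabla\p-3f)
\le\sigma\int\chi_\p\,Y(A,\xi)\cdot\nabla g+\delta\int_{B_1}f .
\end{equation}
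\end{lemma}
\begin{proof}
Suppose that \eqref{local} fails for a sequence with $\eps\to0$ and
$k\to\infty$. We omit the index of the sequence. The left side of \eqref{local}
is nonpositive and $\int\nabla g=0$. Thus \eqref{iso} gives
$\delta\Lambda\le C\min(1,\Lambda^{d/(d-1)}+\eps\Lambda)$, so that $\Lambda$
stays bounded above and away from zero.

Along a subsequence, $A$ and $\xi$ converge, $\p\to2\chi-1$ with $\chi=1_F$, and
$f\rightharpoonup\lambda$, $\eps\nabla\p\otimes\nabla\p\rightharpoonup\sM$ as
measures on $B_1$. Here $\sM\ge0$ and $\tr\sM\le2\lambda$. Let $\mathsf s$ be the
restriction of $\Hd$ to $\partial^*F$. We show that
\begin{equation}\label{limineq}
A:\sM-3\lambda\le\sigma(An\cdot n-3)\,\mathsf s .
\end{equation}
By \eqref{alg} and the Gauss-Green formula this contradicts the failure of
\eqref{local}.

The part of $A:\sM-3\lambda$ that is singular with respect to $\mathsf s$ is
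nonpositive. So we may assume that $\chi$ is not constant, and we need only
consider the densities $\lambda_0$ and $\sM_0$ with respect to $\mathsf s$. By
\eqref{noether},
\[
\Div\big(fI-\eps\nabla\p\otimes\nabla\p-\mu\p I\big)=-\p\nabla\mu .
\]
Testing with a field $X\in C_c^\infty(B_1)^d$ such that $\int\chi\Div X\ne0$, and
using Poincar\'e's inequality, we see that the mean value of $\mu$ is bounded.
In the limit we obtain $\Div(\lambda I-\sM-hI)\in L^2$ for some $h\in L^2$.

Now blow up at $\mathsf s$-almost any point, with the normalization $r^{1-d}$.
The absolutely continuous terms and the singular parts have density zero there.
Hence the constant matrix $\lambda_0I-\sM_0$, times surface measure on the
hyperplane $n^\perp$, is divergence free. This means $\sM_0n=\lambda_0n$.
Therefore
\[
\sM_0=\lambda_0\,n\otimes n+\sM_1,\qquad \sM_1\ge0,\quad\sM_1n=0 .
\]
For every unit vector $\omega$ we have
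$-\omega\cdot\nabla G_k(\p)\le\frac\eps2(\omega\cdot\nabla\p)^2+f-\frac\eps2|\nabla\p|^2$.
In the limit,
$\sigma\,\omega\cdot n\le\frac12\sM_0\omega\cdot\omega+\lambda_0-\frac12\tr\sM_0$.
Letting $\omega\to n$ within a countable dense set, we find
$\tr\sM_1\le2(\lambda_0-\sigma)$. Consequently
\[
A:\sM_0\le\lambda_0An\cdot n+2(\lambda_0-\sigma)
\le\sigma An\cdot n+3(\lambda_0-\sigma),
\]
which is \eqref{limineq}.
\end{proof}

\begin{lemma}\label{lem:stress}
Let $A,\xi\in C_c^1(\Omega)$ with $|A|_\op\le1$ and $|\xi|\le1$, and let
$Y=Y(A,\xi)$. Given $\delta>0$, take $L$ from Lemma~\ref{lem:local} and set
$r=L\eps_k$. Then for all large $k$, and all $\p_k\in H^2(\Omega_k;[-1,1])$ with
$\mu_k\in H^1(\Omega_k)$,
\[
\int(\eps_kA\nabla\p_k\cdot\nabla\p_k-3f_k)
\le\sigma\int\chi_{\p_k}\Div Y+C(\delta+r)\int f_k+Cr^3\|\nabla\mu_k\|^2 .
\]
The constant $C$ depends only on $A$, $\xi$, $g$ and $W$.
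\end{lemma}
\begin{proof}
Use the partition of unity $g_j(x)=g(x/r-j)$, with balls $B^j=B_r(rj)$ of bounded
overlap. Only balls that meet the support of $A$ or of $\xi$ need to be
considered. On $B^j$ we replace $A$ and $\xi$ by their values at the center. On
the left side this costs at most $Cr\int_{B^j}f_k$. On the right side it costs
$\sigma\int\chi_{\p_k}\Div\big(g_j(Y-Y(rj))\big)$. The divergence here is bounded
and has mean zero, so by the rescaled form of \eqref{iso} this is again at most
$Cr\int_{B^j}f_k$ in absolute value.

Rescaling $B^j$ to $B_1$ turns $\eps_k$ into $1/L$ and $\mu_k$ into $r\mu_k$, and
it multiplies the energy by $r^{1-d}$. If
$r^{4-d}\int_{B^j}|\nabla\mu_k|^2\le1$, we use \eqref{local}. There are at most
$Cr^{4-d}\|\nabla\mu_k\|^2$ other balls. On each of them the left side is
nonpositive and the term with $Y$ is at least $-Cr^{d-1}$. Summation over $j$
gives the claim.
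\end{proof}

\section{Proof of the Main Results}\label{sec:proof}

\subsection{Passage to the limit}

We prove Theorem~\ref{thm:limit}, passing to subsequences without mention. By
\eqref{energyk}, the quantities $\sup_tE_k$, $\int_0^\infty Q_k$ and
$m_k\int_0^\infty\|\nabla\mu_k\|^2$ are bounded. Since $\rho_k\ge\rho_k^g$,
Assumption~\ref{ass:approx}(i) gives
\begin{equation}\label{small}
J_k\to0\text{ in }L^2(L^2),\qquad v_k\otimes J_k\to0\text{ in }L^2(L^1),\qquad
\eps_k^3\int_0^\infty\|\nabla\mu_k\|^2\,dt\to0 .
\end{equation}
Each $E_k$ agrees almost everywhere with a nonincreasing function. By Helly's
theorem these functions converge, outside a countable set, to a nonincreasing
right-continuous function $E\le E_0$. We redefine $E(0)=E_0$.

\medskip\noindent{\bf The phases.}
The family $\{\p_k(t)\}_{k,t}$ is relatively compact in $L^1_\loc$, by
Lemma~\ref{lem:static}(a) for $k\to\infty$ and by Rellich's theorem for bounded
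$k$. The equation $\partial_t\rho_k+\Div(\rho_kv_k+J_k)=0$ makes $\p_k$
equicontinuous in time in the sense of distributions. Hence $\p_k\to2\chi-1$ in
$C([0,T];L^1_\loc)$ for all $T$, with $\chi(t)=1_{F(t)}$. Let $v$ be the weak-$*$
limit of $\rho_kv_k$. Then \eqref{transport} follows, and $v=0$ outside $F$.

For bounded $\Omega$, \eqref{transport} gives $|F(t)|=|F_0|$ at once. For
$\Omega=\R^d$, let $\zeta_R$ be a standard cutoff function at radius $R$. Testing
with $\zeta_R^2$ shows that $(\int\chi\zeta_R^2)^{1/2}$ has Lipschitz constant
$C/R$ in time, and we let $R\to\infty$.

\medskip\noindent{\bf The measures $\nu_t$.}
Give $[0,\infty)$ the probability measure $e^{-t}dt$ and consider the maps
\[
t\mapsto\big(t,\rho_kv_k(t),Q_k(t)\big)\in[0,\infty)\times L^1_\loc\times[0,\infty).
\]
For each $M$, the functions $\rho_kv_k(t)$ with $Q_k(t)\le M$ form a relatively
compact set, by Lemma~\ref{lem:static}(b) and Rellich's theorem. So the laws of
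these maps are tight. By the theorems of Prokhorov and Skorokhod \cite{Bil},
there are random times $T_k$ with law $e^{-t}dt$ such that almost surely
\[
T_k\to T_\infty,\qquad\rho_kv_k(T_k)\to U\text{ in }L^1_\loc,\qquad
Q_k(T_k)\text{ has a finite limit.}
\]
Almost surely we also have $E_k(T_k)\to E(T_\infty)$ and
$\p_k(T_k)\to2\chi(T_\infty)-1$. Let $\nu_t$ be the conditional law of $U$ given
$T_\infty=t$.

We apply Lemma~\ref{lem:static}(b) to each sample. It shows that $\nu_t$ is
concentrated on $\St(F(t))$ and that
\begin{equation}\label{Elsc}
\big\langle\tfrac12\|u\|^2+\sigma c_F(u)\big\rangle+\sigma P(F)\le E
\qquad\text{for almost all }t .
\end{equation}
Taking expectations and using Vitali's theorem, we obtain $v=\av u$ and
$\eta_kDv_k\rightharpoonup\eta\av{e(u)}$ in $L^2(L^2)$. Fatou's lemma gives
$2\eta\int_s^t\av{\|e(u)\|^2}\le\liminf\int_s^tQ_k$. Together with
\eqref{energyk} and the right-continuity of $E$ this proves \eqref{energy}. Since
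$\av{\|u\|^2}=\|v\|^2+\av{\|u-v\|^2}$, inequality \eqref{Elsc} is the second
condition in \eqref{defect}.

\medskip\noindent{\bf The momentum equation.}
Let $\mathsf T$ be the weak-$*$ limit of
$\rho_kv_k\otimes v_k+\eps_k\nabla\p_k\otimes\nabla\p_k$ in the dual of
$L^1(0,\infty;C_0(\Omega))$, and define
\[
\sR=\mathsf T-v\otimes v\,dx-\sigma\,n\otimes n\,\Hd|_{\partial^*F}.
\]
By \eqref{small} the momentum equation in \eqref{AGG} converges to
\eqref{momentum}. It remains to bound $\sR$.

Let $A,\xi$ be as in Lemma~\ref{lem:stress}. The quadratic form
$q(w)=\frac32|w|^2-Aw\cdot w$ is nonnegative, and $\rho_kq(v_k)\ge q(\rho_kv_k)$.
Therefore
\begin{multline*}
\int A:(\rho_kv_k\otimes v_k+\eps_k\nabla\p_k\otimes\nabla\p_k)-3E_k\\
\le-\int q(\rho_kv_k)+\int(\eps_kA\nabla\p_k\cdot\nabla\p_k-3f_k).
\end{multline*}
We insert Lemma~\ref{lem:stress} and integrate against a nonnegative function of
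time with compact support. We let $k\to\infty$, using \eqref{small} and weak
lower semicontinuity, and then $\delta\to0$. For almost all $t$ this gives
\[
\int A:d\mathsf T-3E\le-\int q(v)\,dx
+\sigma\int_{\partial^*F}Y(A,\xi)\cdot n\,d\Hd .
\]
By separability the exceptional times can be chosen independently of $A$ and
$\xi$. At a fixed time we let $\xi\to n$ in $L^1(\Hd|_{\partial^*F})$. The
equality case of \eqref{alg} yields
\[
\int A:d\sR\le3E-\tfrac32\|v\|^2-3\sigma P(F)=3\D .
\]
Hence the limit is a weak solution.

\medskip\noindent{\bf Convergence to a smooth solution.}
Suppose that the data are those of a smooth solution on $[0,T]$. By
Theorem~\ref{thm:unique}, which is proved below independently of this
subsection, $\chi=\chi^*$, $v=\chi^*V$ and $\D=0$. For almost all $t\le T$ we
then have $E_k(t)\to\frac12\|v\|^2+\sigma P(F)$, while
$\liminf\int f_k\ge\sigma P(F)$. Thus
$\limsup\int_0^T\!\int\rho_k|v_k|^2\le\int_0^T\|v\|^2$. Expanding the square
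gives $\int_0^T\!\int\rho_k|v_k-V|^2\to0$. The limit does not depend on the
subsequence, so the whole sequence converges. \hfill$\Box$

\subsection{Initial data and the size of the defect}

We prove Theorem~\ref{thm:exist}. First we construct prepared data.

Let $\bar v_0$ be the orthogonal projection of $v_0$ onto the $L^2$-closure of
$\{\chi_0\psi:\psi\in C^\infty_{0,\sigma}(\Omega)\}$. Then
$\|\bar v_0\|\le\|v_0\|$, and $\int\bar v_0\cdot\psi=\int v_0\cdot\psi$ for all
such $\psi$. Choose $v_k(0)\in C^\infty_{0,\sigma}(\Omega_k)$ with
$\chi_0v_k(0)\to\bar v_0$ in $L^2$. Take $W_k$ from \eqref{logpot} with
$\theta_c=(2\sigma/\pi)^2$, and choose $\theta_k\to0$ and $\rho_k^g\to0$ so fast
that $(\rho_k^g+1-b_k)\|v_k(0)\|^2\to0$. Set $m_k=\rho_k^g/k$ and
$\eta_k^g=\eta/k$.

For fixed $k$, the Modica-Mortola theorem \cite{Mod} provides functions
$\p^\eps\in H^1(\Omega_k;[-b_k,b_k])$ that converge to $b_k(2\chi_0-1)$ in
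$L^1(\Omega_k)$ as $\eps\to0$. The upper limit of their free energies is at most
$P(F_0)\int_{-b_k}^{b_k}\sqrt{2W_k}$. We take $\p_k(0)=\p^{\eps_k}$ with
$\eps_k\le m_k$ sufficiently small. Then $\sqrt{\rho_k}\,v_k(0)$ and
$\rho_kv_k(0)$ converge to $\bar v_0$ in $L^2$, and the data are prepared.
Theorem~\ref{thm:limit} now yields a weak solution for all data satisfying
Assumption~\ref{ass:data}.

To make the defect small, take such a solution and let $t_1$ be the largest time
such that $\D\le\delta$ almost everywhere on $(0,t_1)$. Suppose $t_1<\infty$. By
\eqref{momentum}, each function $t\mapsto\int v(t)\cdot\psi$ with
$\psi\in C^\infty_{0,\sigma}(\Omega)$ has a continuous representative. Choose
$s_j\downarrow t_1$ outside the exceptional null set, such that
$\D(s_j)>\delta(s_j)$ and $v(s_j)\rightharpoonup v_1$ in $L^2$. Then $v_1$
vanishes outside $F(t_1)$, and $\int v_1\cdot\psi$ is the value of the continuous
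representative at $t_1$. By lower semicontinuity,
\[
\tfrac12\|v_1\|^2+\sigma P(F(t_1))\le E(t_1)-\delta(t_1).
\]
For $t>t_1$ we replace the solution by one with initial data $(F(t_1),v_1)$ at
time $t_1$. The result is again a weak solution, because the boundary terms at
$t_1$ cancel in \eqref{transport} and \eqref{momentum} and the energy only drops.

We repeat this procedure from time $t_1$ on. A restart at time $t_j$ lowers the
energy by at least $\delta(t_j)$. Hence only finitely many restarts occur in any
bounded interval, and we obtain a weak solution on $[0,\infty)$ with
$\D\le\delta$ almost everywhere. \hfill$\Box$

\subsection{Integration by parts on rough domains}

In the rest of the paper a smooth solution on $[0,T]$ is fixed. Constants may
depend on it, but not on $t\in[0,T]$ or on the weak solution. For unit vectors
$n$ we have
\begin{equation}\label{coerc}
|n-\xi|^2+\vartheta^2+(1-|\xi|^2)\le C(1-n\cdot\xi).
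\end{equation}

\begin{lemma}\label{lem:ibp}
Let $S$ be a symmetric matrix field, bounded in $C^1(\Omega)$, with $S\xi=0$ on
$\Gamma$. Let $F$ have finite volume and perimeter, $\chi=1_F$, $z\in\St(F)$, and
\[
\X=\int_{\partial^*F}(1-n\cdot\xi)\,d\Hd+c_F(z)+\int|\chi-\chi^*|\,|\vartheta|\,dx .
\]
Then
\[
\Big|\int_F\big(S:e(z)+z\cdot\Div S\big)\,dx\Big|
\le C\|S\|_{C^1}\sqrt\X\,\big(\|z\|+\|e(z)\|\big).
\]
\end{lemma}
\begin{proof}
Let $\|S\|_{C^1}\le1$ and $N=\|z\|+\|e(z)\|$, and denote the integral by $I(S)$.
For $x_0\in\Gamma$ let $n_0$ be the normal of $\Gamma$ at $x_0$. Fix $r>0$,
independent of $x_0$ and $t$, such that
\[
|\xi-n_0|\le\tfrac18,\qquad|\nabla\sd-n_0|\le\tfrac18
\qquad\text{on }B_{8r}(x_0)\Subset\Omega .
\]
The expression $I(S)$ is linear in $S$, and the condition on $\Gamma$ is
preserved under multiplication by scalar functions. By a partition of unity it
suffices to treat three cases.

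\emph{Case 1: $S$ is supported in $\{\sd\ge r/4\}$.} The intersection of $F$ with
this set has measure at most $C\X$. The Cauchy-Schwarz inequality gives the
claim.

In the other two cases we choose unit vectors $\omega_j$,
$1\le j\le d(d+1)/2$, such that the matrices $\omega_j\otimes\omega_j$ form a
basis of the symmetric matrices. Writing $S=\sum_js_j\,\omega_j\otimes\omega_j$
and slicing, we get
\begin{equation}\label{slice}
I(S)=\sum_j\int_{\omega_j^\perp}\int_\R
\frac{d}{d\tau}\big(s_j\,z\cdot\omega_j\big)(x_0+y+\tau\omega_j)\,d\tau\,dy ,
\end{equation}
where the derivative is the approximate one. By the Cauchy-Schwarz inequality,
any set of $y$ of measure at most $C\X$ contributes at most $C\sqrt\X N$.

\emph{Case 2: $S$ is supported in a ball with center $x_0$ contained in
$\{\sd\le-r/4\}$.} In this ball $1-n\cdot\xi\ge c$. So the part of
$\partial^*F\cup J_z$ in the ball has $\Hd$-measure at most $C\X$, and so has its
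projection to $\omega_j^\perp$. On almost every line that misses this set,
$s_jz\cdot\omega_j$ is absolutely continuous with compact support, and the inner
integral in \eqref{slice} vanishes.

\emph{Case 3: $S$ is supported in $B_r(x_0)$ with $x_0\in\Gamma$.} We choose the
$\omega_j$ with $\omega_j\cdot n_0\ge\frac12$, by rotating one fixed family.
Consider the segments
\[
\ell_y=\{x_0+y+\tau\omega_j:|\tau|<7r\}\subset B_{8r}(x_0),\qquad
y\in\omega_j^\perp,\ |y|<r .
\]
Along them $\partial_\tau\sd\ge\frac38$, and $|\sd|\le r$ at $\tau=0$. Hence
$\sd\le-r$ for $\tau\le-6r$ and $\sd\ge r$ for $\tau\ge6r$. The set
\[
K=\{x\in\partial^*F\cap B_{8r}(x_0):|n-n_0|>\tfrac14\}\cup(J_z\setminus\partial^*F)
\]
satisfies $\Hd(K)\le C\X$ by \eqref{coerc}. At the points of
$\partial^*F\cap B_{8r}(x_0)$ outside $K$ we have $n\cdot\omega_j\ge\frac14$, so
there $\chi$ jumps down along $\ell_y$.

Call $y$ \emph{good} if $\ell_y$ misses $K$ and $\chi$ jumps exactly once on
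$\ell_y$, and \emph{bad} otherwise. Up to a null set of $y$, if $\ell_y$ misses
$K$, then $\chi$ is nonincreasing on it. If such a $y$ is bad, then $\chi$ is
constant on $\ell_y$. It therefore differs from $\chi^*$ on one of the two end
pieces $6r<|\tau|<7r$, and $\int_{\ell_y}|\chi-\chi^*||\vartheta|\ge c$. We
conclude that
\begin{equation}\label{bad}
\Hd(\{y\text{ bad}\})\le C\X .
\end{equation}

Let $Z_j$ be the set of points of $\partial^*F\cap B_r(x_0)$ that lie on good
segments. On any segment, the number of downward jumps exceeds the number of
upward jumps by at most one, and the upward jumps lie in $K$. By the area formula
and \eqref{bad},
\begin{equation}\label{badarea}
\Hd\big(\partial^*F\cap B_r(x_0)\setminus Z_j\big)
\le\Hd(K)+4\big(\Hd(\{y\text{ bad}\})+\Hd(K)\big)\le C\X .
\end{equation}

Let $z^-$ be the trace of $z$ from the side of $F$ on $\partial^*F\cap J_z$, and
let $z^-=0$ on $\partial^*F\setminus J_z$. Consider a good segment that crosses
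$\partial^*F$ at a point of $Z_j$. The part of it in $F$ is an interval of length
at least $6r$, on which $z\cdot\omega_j$ is in $H^1$, with boundary value
$z^-\cdot\omega_j$ at the crossing. The one-dimensional trace inequality and the
area formula give
\begin{equation}\label{trace}
\int_{Z_j}|z^-\cdot\omega_j|^2\,d\Hd\le CN^2 .
\end{equation}
On every good segment the inner integral in \eqref{slice} equals the value of
$s_jz^-\cdot\omega_j$ at the crossing. With \eqref{bad} we obtain
\[
I(S)=\sum_j\int_{Z_j}s_j\,(z^-\cdot\omega_j)(n\cdot\omega_j)\,d\Hd+O(\sqrt\X N).
\]
Let $Z=\bigcap_jZ_j$. By \eqref{badarea} and \eqref{trace}, replacing each $Z_j$
by $Z$ changes the sum by $O(\sqrt\X N)$. On $Z$ the integrands add up to
$z^-\cdot Sn$. Since the $\omega_j$ span $\R^d$, \eqref{trace} gives
$\|z^-\|_{L^2(Z)}\le CN$. Finally, $S\xi=0$ on $\Gamma$ implies
$|Sn|\le C(|n-\xi|+|\vartheta|)$, so that $\|Sn\|_{L^2(Z)}^2\le C\X$ by
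\eqref{coerc}. This proves the lemma.
\end{proof}

\subsection{Relative energy inequality}\label{sec:rel}

We prove Theorem~\ref{thm:unique}. Let $D_t=\partial_t+V\cdot\nabla$,
$w=v-\chi V$ and $z=u-\chi V$. Then $z\in\St(F)$, $\av z=w$,
$e(z)=e(u)-\chi DV$ and $c_F(z)=c_F(u)$. By the definition of $\D$ and the
Gauss-Green formula,
\[
\E=E-\int v\cdot V+\tfrac12\int\chi|V|^2-\sigma\int\chi\Div\xi
+\int(\chi-\chi^*)\vartheta .
\]
We use \eqref{energy} for the first term and \eqref{momentum} with $\psi=V$ for
the second. For the other terms we use \eqref{transport} in the form
\[
\frac d{dt}\int\chi\zeta=\int(\chi D_t\zeta+w\cdot\nabla\zeta).
\]
The function $\zeta=\vartheta$ is admissible also for $\Omega=\R^d$, since it is
constant outside a compact set and the volume is conserved. For almost all $t$
the result is
\begin{equation}\label{relineq}
\E(t)+2\eta\int_0^t\av{\|e(z)\|^2}\,d\tau\le\E(0)+\int_0^t(I_1+I_2+I_3)\,d\tau ,
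\end{equation}
where
\begin{align*}
I_1&=-\int w\otimes w:DV-\int DV:d\sR+\int(\chi-\chi^*)D_t\vartheta,\\
I_2&=-\sigma\int\chi\,D_t\Div\xi-\sigma\int_{\partial^*F}n\otimes n:DV\,d\Hd,\\
I_3&=-\int w\cdot\big(D_tV+\sigma\nabla\Div\xi-\nabla\vartheta\big)
-2\eta\int\av{e(z)}:DV .
\end{align*}
Since $\Gamma$ moves with $V$, the function $D_t\sd$ vanishes on $\Gamma$. Hence
$|D_t\vartheta|\le C|\vartheta|$, and \eqref{defect} gives $|I_1|\le C\E$.

As $\Div V=0$, we have $D_t\Div\xi=\Div(D_t\xi-(\xi\cdot\nabla)V)$. With
$(\nabla V)_{ij}=\partial_jV_i$ it follows that
\begin{align*}
I_2&=-\sigma\int_{\partial^*F}\Big(n\cdot D_t\xi+n\cdot\nabla V(n-\xi)\Big)d\Hd\\
&=-\sigma\int_{\partial^*F}\Big((n-\xi)\cdot(D_t\xi+\nabla V^T\xi)
+\tfrac12D_t|\xi|^2+(n-\xi)\cdot\nabla V(n-\xi)\Big)d\Hd .
\end{align*}
Near $\Gamma$ we have $D_t\nabla\sd+\nabla V^T\nabla\sd=\nabla D_t\sd$, and this
vector is normal to $\Gamma$ on $\Gamma$. Also $D_t\gamma(\sd)=O(\vartheta^2)$.
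Therefore $D_t|\xi|^2=O(\vartheta^2)$, and
$D_t\xi+\nabla V^T\xi=a\xi+O(\vartheta)$ with a bounded function $a$. Since
$(n-\xi)\cdot\xi=(1-|\xi|^2)-(1-n\cdot\xi)$, inequality \eqref{coerc} gives
$|I_2|\le C\E$.

For $I_3$ we set
\[
S=2\eta DV-(p-\sigma\Div\xi+\vartheta)I,\qquad
\mathbf r=D_tV-\Div(2\eta DV-pI).
\]
On $\Gamma$ we have $\Div\xi=H$ and $\vartheta=0$, so the boundary condition in
\eqref{FS} says that $S\xi=0$ there. The field $\mathbf r$ is smooth and bounded
and vanishes on $F^*$, so $|\mathbf r|\le C(1-\chi^*)|\vartheta|$. Using
$\tr e(z)=0$ we find
\[
I_3=-\Big\langle\int_F\big(S:e(z)+z\cdot\Div S\big)\Big\rangle
-\int w\cdot\mathbf r .
\]
The last integral is bounded by
$\|w\|^2+C\int\chi(1-\chi^*)\vartheta^2\le C\E$. To the first term we apply
Lemma~\ref{lem:ibp} for each $u$. By \eqref{defect} we have $\av\X\le C\E$ and
$\av{\|z\|^2}=\|w\|^2+\av{\|u-v\|^2}\le2\E$. Young's inequality gives
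\[
|I_3|\le\eta\av{\|e(z)\|^2}+C\E .
\]
The estimate of the theorem follows from \eqref{relineq} and Gronwall's lemma.
If the initial data agree, then $\E(0)=0$, and every term in \eqref{relE}
vanishes for almost all $t$. \hfill$\Box$

\appendix
\section{Appendix}

The same argument bounds the error made by neglecting the gas in a sharp
interface model. Let $0<\rho^g\le1$ and $\eta^g>0$, and set
$\rho=\chi+\rho^g(1-\chi)$ and $\hat\eta=\eta\chi+\eta^g(1-\chi)$.

By a \emph{two-phase solution} we mean $(F,v,\sR,E)$, with $F$ and $\sR$ as in
Definition~\ref{def:weak} and $v\in L^\infty(L^2_\sigma)\cap L^2(0,T;H^1_0)$,
such that the following hold:
\begin{itemize}
\item equation \eqref{transport} with flux $\chi v$;
\item equation \eqref{momentum} with $\rho v$, $\rho v\otimes v$, $\hat\eta Dv$
and the initial momentum $\rho v(0)$ in place of $v$, $v\otimes v$,
$\eta\av{e(u)}$ and $v_0$;
\item $E(t)+\int_0^t\!\int2\hat\eta|Dv|^2\le E(0)$, and
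$\|\sR\|_{\mathcal M}\le3\D$ for $\D=E-\frac12\int\rho|v|^2-\sigma P(F)$, with
$\D(0)=0$.
\end{itemize}
Oriented varifold solutions, as considered in \cite{FH}, are of this kind. To see
this, integrate \eqref{alg} against the varifold and let $\xi\to n$.

\begin{theorem}
Given a smooth solution of \eqref{FS} on $[0,T]$, define $\E$ by \eqref{relE}
with $\frac12\int\rho|v-V|^2$ as the kinetic term. Then every two-phase solution
satisfies
\[
\E(t)\le C\big(\E(0)+\rho^g+\eta^g\big)\qquad\text{for almost all }t\in(0,T),
\]
with $C$ independent of $\rho^g$ and $\eta^g$.
\end{theorem}
\begin{proof}
The density satisfies $\partial_t\rho+\Div(\rho v)=0$. So the computation of
Section~\ref{sec:rel} applies with $w=z=\chi(v-V)\in\St(F)$. The only additional
terms in the integrand on the right side of \eqref{relineq} are
\begin{multline*}
-\rho^g\int(1-\chi)(v-V)\cdot\big(D_tV+(v-V)\cdot\nabla V\big)\\
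-2\eta^g\int(1-\chi)Dv:(Dv-DV).
\end{multline*}
The first is at most $C(\E+\rho^g)$, and the second is at most
$\frac{\eta^g}2\|DV\|^2$. Gronwall's lemma completes the proof.
\end{proof}

\end{document}
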